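\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathsf{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Db}{\mathsf{D}^{\rm b}}
\newcommand{\coh}{\operatorname{\mathsf{coh}}}
\newcommand{\add}{\operatorname{\mathsf{add}}}
\newcommand{\Fac}{\operatorname{\mathsf{Fac}}}
\newcommand{\Coll}{\operatorname{Coll}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}

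\begin{document}
\title{Helices, silting mutations and free braid group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the braid group acts freely on the full exceptional collections of sheaves on $\PP^n$ for every $n$. The same holds for the full $(n+1)$-block collections of sheaves on any smooth projective variety of dimension $n$. For the orbit of the Beilinson collection, we show that the bundles occurring in it are determined by their slopes, that the stabiliser of the Gram matrix is infinite cyclic, and that the associated spherical twists on local $\PP^n$ generate a free group.
\end{abstract}
\maketitle

\section{Introduction}

The braid group $B_N$ acts by mutations on the exceptional collections of length $N$ in a triangulated category \cite{GR,Bo}. Starting from Beilinson's collection $(\OO,\ldots,\OO(n))$ on $\PP^n$ \cite{Be}, this action produces infinitely many exceptional bundles. It also governs a family of t-structures on the total space of the canonical bundle \cite{Br}, and the Stokes matrices of quantum cohomology \cite{G,CDG}. There are two basic questions about such an action: whether it is transitive, and whether it is free. Transitivity up to shifts was conjectured by Bondal--Polishchuk \cite{BP}. It fails in general \cite{CHS}, even on smooth projective varieties \cite{N2,OY}. Freeness is the question whether two sequences of mutations can give the same collection for any reason other than the braid relations. For collections of sheaves it is known on $\PP^2$ (see \cite{GR,Br}) and, by work of Nordskova \cite{N1}, on $\PP^3$ and the other Fano threefolds with a full collection of four bundles. To our knowledge it has been open on $\PP^n$ for every $n\geq4$.

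The aim of this paper is to settle the question of freeness for these collections in all dimensions. We allow the terms of a collection to be \emph{blocks}, that is, direct sums of mutually orthogonal exceptional objects. Let $\sigma_1,\ldots,\sigma_{N-1}$ be the standard generators of $B_N$ and put $\delta=\sigma_1\sigma_2\cdots\sigma_{N-1}$. Our main result is the following.

\begin{theorem}[Theorems~\ref{main1}, \ref{main2} and~\ref{main3}]\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n\geq1$, and let $N=n+1$.
\begin{itemize}
\item[(1)] The group $B_N$ acts freely on the set of full $N$-block collections of coherent sheaves on $X$. In particular, it acts freely on the set of full exceptional collections of sheaves on $\PP^n$.
\item[(2)] The blocks occurring in one orbit are in bijection with the cosets of $B_{N-1}$ in $B_N$. They are totally ordered by the relation $\Hom(E,F)\neq0$.
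\item[(3)] Two bundles occurring in the orbit of the Beilinson collection are isomorphic if they have the same slope. The stabiliser in $B_N$ of the Gram matrix of this collection is generated by $\delta$.
\item[(4)] If $n\geq2$, the spherical twists along $\OO,\ldots,\OO(n)$ on the total space of $\omega_{\PP^n}$ generate a free group of rank $N$.
\end{itemize}
\end{theorem}

Parts (1) and (2) also apply to Kapranov's collections on quadrics and Grassmannians \cite{Ka}, and to three-block collections on del Pezzo surfaces \cite{KN}. We prove them for abstract triangulated categories, so that noncommutative examples are included. For $n=2$, the first statement of (3) goes back to Dr\'ezet--Le Potier \cite{DL}, and (4) follows from \cite{Br,BM}. We do not address transitivity on $\PP^n$.

Our approach comes from the work of Mizuno--Yang \cite{MY} on derived preprojective algebras, which builds on Brav--Thomas \cite{BT}. They realise the generators of a braid group as silting mutations, obtain a monotone map from the group to the poset of silting objects, and use the order to prove injectivity in Dynkin type. We show that such a monotone map exists in our setting too. Their last step, which compares least common multiples on the two sides, does not carry over (Remark~\ref{rem:join}). Instead we follow one summand of the silting object at a time, through the class of objects it generates, and we refine the partial order on $B_N$ to Dehornoy's total order. The principle that a $\sigma$-positive braid is detected by a monotone quantity is due to Dehornoy \cite{De}.

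Section~\ref{s:prelim} collects the definitions and known results that we use. Theorem~\ref{thm:main} is proved in Section~\ref{s:main}.

\subsection*{Notation and convention}
We work over a field $K$ and write $D$ for the $K$-dual. Varieties are geometrically connected. We denote by $\T$ a $K$-linear triangulated category in which
\[
\Hom^\bullet(Y,Y')=\bigoplus_{p\in\ZZ}\Hom^p(Y,Y')[-p],\qquad \Hom^p(Y,Y')=\Hom(Y,Y'[p]),
\]
is finite-dimensional for all $Y$ and $Y'$. Objects and collections are considered up to isomorphism. For an object $Y$ of an abelian category, $\Fac Y$ is the class of quotients of finite direct sums of copies of $Y$. Braids act on the left, so a word is applied from right to left.

\section{Preliminaries}\label{s:prelim}

In this section we recall silting mutations, mutations of block collections and the Dehornoy order.

\subsection{Silting objects}
An object $M$ of $\T$ is \emph{silting} if it generates $\T$ as a thick subcategory and $\Hom^p(M,M)=0$ for $p>0$. It is \emph{tilting} if the vanishing holds for $p<0$ as well. We write $M\geq M'$ if $\Hom^p(M,M')=0$ for all $p>0$. This is a partial order on silting objects, taken up to additive equivalence \cite[Theorem 2.11]{AI}.

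Let $M=F\oplus Y$ be silting, where $F\neq0$ has no summand in common with $Y$. Suppose that $L\to Y'\to F\to L[1]$ is a triangle whose second map is a right $\add Y$-approximation. Then $L\oplus Y$ is called a \emph{right mutation} of $M$ at $F$. It is silting, and $L\oplus Y>M$ \cite[Section 2]{AI}.

\subsection{Block collections}\label{ss:blocks}
An object $E$ is \emph{exceptional} if $\Hom^\bullet(E,E)=K$. A \emph{block} is a non-zero direct sum $E=\bigoplus_aE^a$ of exceptional objects with $\Hom^\bullet(E^a,E^b)=0$ for $a\neq b$.

\begin{definition}
A \emph{full $N$-block collection} is a sequence $\EE=(E_1,\ldots,E_N)$ of blocks which generates $\T$ and satisfies $\Hom^\bullet(E_j,E_i)=0$ for $i<j$. We write $\EE_i=E_i$ and $T_\EE=E_1\oplus\cdots\oplus E_N$.
\end{definition}

A full exceptional collection is the special case where all the blocks are indecomposable. For a block $E$ and an object $Y$, the evaluation and coevaluation maps give triangles
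\begin{gather}
L_EY\to\bigoplus_a\Hom^\bullet(E^a,Y)\otimes E^a\to Y\to L_EY[1],\label{eq:left}\\
Y\to\bigoplus_aD\Hom^\bullet(Y,E^a)\otimes E^a\to R_EY\to Y[1].\label{eq:right}
\end{gather}
Assume that $\T$ has a full $N$-block collection, with $N\geq2$. We use the following standard facts \cite{Bo,BK}; see \cite{BS} for the language of blocks.
\begin{itemize}
\item[(a)] The group $B_N$ acts on full $N$-block collections. The generator $\sigma_i$ replaces $(E_i,E_{i+1})$ by $(L_{E_i}E_{i+1},E_i)$, and $\sigma_i^{-1}$ replaces it by $(E_{i+1},R_{E_{i+1}}E_i)$.
\item[(b)] The category $\T$ has a Serre functor $\nu$. If $\theta=\nu[1-N]$, then
\[
\delta\EE=(L_{E_1}\cdots L_{E_{N-1}}E_N,E_1,\ldots,E_{N-1})=(\theta E_N,E_1,\ldots,E_{N-1}).
\]
\end{itemize}
The \emph{helix} of $\EE$ is the sequence $(E_j)_{j\in\ZZ}$ defined by $E_{j-N}=\theta E_j$. By (b), its segments of length $N$ are the collections $\delta^k\EE$ with $k\in\ZZ$.

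\subsection{The Dehornoy order}
A braid is \emph{$\sigma_m$-positive} if it is represented by a word in $\sigma_1^{\pm1},\ldots,\sigma_{m-1}^{\pm1}$ and $\sigma_m$ which contains $\sigma_m$ at least once. We identify $B_{N-1}$ with $\langle\sigma_1,\ldots,\sigma_{N-2}\rangle$.

\begin{theorem}[\cite{De}, see also \cite{DDRW}]\label{thm:Dehornoy}
If $\beta\in B_N$ is not the identity, then $\beta$ or $\beta^{-1}$ is $\sigma_m$-positive for some $m$.
\end{theorem}

This is often stated with the lowest index in place of the highest one. The two versions are exchanged by the automorphism $\sigma_i\mapsto\sigma_{N-i}$. The \emph{Dehornoy order} is the total order in which $\alpha<\beta$ if $\beta\alpha^{-1}$ is $\sigma_m$-positive for some $m$. It refines the partial order given by the positive braid monoid $B_N^+$.

We also need the following consequence of the relations $\delta\sigma_i\delta^{-1}=\sigma_{i+1}$ and $\sigma_{N-1}^{-1}=\delta^{-1}\sigma_1\cdots\sigma_{N-2}$:
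\begin{equation}\label{eq:generators}
B_N\text{ is generated as a monoid by }\delta,\ \delta^{-1}\text{ and }\sigma_{N-1}.
\end{equation}

\section{Main results}\label{s:main}

Let $\T$ have a full $N$-block collection, with $N\geq2$. We fix a bounded t-structure $(\T^{\leq0},\T^{\geq0})$ whose heart $\A$ satisfies
\[
\theta(\A)=\A.
\]
Let $\Coll(\A)$ be the set of full $N$-block collections with all terms in $\A$. The main example is $\T=\Db(\coh X)$ and $\A=\coh X$, where $X$ is smooth projective of dimension $N-1$. In that case $\theta=-\otimes\omega_X$.

\subsection{Block mutations and silting mutations}

We first identify the generators of $B_N$ with silting mutations.

\begin{proposition}\label{prop:mutation}
The set $\Coll(\A)$ is stable under $B_N$. For $\EE\in\Coll(\A)$ and $1\leq i<N$ the following statements hold.
\begin{itemize}
\item[(1)] The object $T_\EE$ is tilting.
\item[(2)] The object $T_{\sigma_i\EE}$ is a right mutation of $T_\EE$ at $E_{i+1}$. Its exchange triangle is a short exact sequence in $\A$
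\begin{equation}\label{eq:exchange}
0\to L_{E_i}E_{i+1}\to\bigoplus_a\Hom(E_i^a,E_{i+1})\otimes E_i^a\to E_{i+1}\to0.
\end{equation}
\item[(3)] If $\beta\alpha^{-1}\in B_N^+$, then $T_{\beta\EE}\geq T_{\alpha\EE}$.
\end{itemize}
\end{proposition}

The stability of $\Coll(\A)$ and statement (1) are due to Bondal--Polishchuk \cite{BP}; see \cite{BS} for blocks. We include their argument.

\begin{proof}
Since $\theta(\A)=\A$, the set $\Coll(\A)$ is stable under $\delta^{\pm1}$. Let $\EE\in\Coll(\A)$. Put $F_0=E_N$ and $F_k=L_{E_{N-k}}F_{k-1}$ for $1\leq k\leq N-1$. Then $F_{k-1}=R_{E_{N-k}}F_k$, and $F_{N-1}=\theta E_N$ lies in $\A$.

If $F_{k-1}\in\T^{\geq0}$, then $\Hom^p(E_{N-k},F_{k-1})=0$ for $p<0$, so $F_k\in\T^{\geq0}$ by \eqref{eq:left}. If $F_k\in\T^{\leq0}$, then $\Hom^p(F_k,E_{N-k})=0$ for $p<0$, so $F_{k-1}\in\T^{\leq0}$ by \eqref{eq:right}. Inducting from both ends, we find that all the $F_k$ lie in $\A$. In particular $\sigma_{N-1}\EE\in\Coll(\A)$. By \eqref{eq:generators}, the set $\Coll(\A)$ is stable under $B_N$.

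(1) Put $E=E_i$, $F=E_{i+1}$ and $L=L_EF$. Since $\Hom^\bullet(F,E)=0$, applying $\Hom^\bullet(-,E^a)$ to \eqref{eq:left} gives
\[
\Hom^p(E^a,F)\cong D\Hom^{-p}(L,E^a).
\]
All three objects lie in $\A$, so both sides vanish unless $p=0$. This proves the required vanishing for adjacent terms. If $j>i+1$, then $E_i$ and $E_j$ are adjacent terms of $\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1}\EE$. Hence $T_\EE$ is tilting.

(2) By (1), the triangle \eqref{eq:left} for $L$ has its three terms in $\A$, so it is the exact sequence \eqref{eq:exchange}. Write $T_\EE=F\oplus Y$. Then $T_{\sigma_i\EE}=L\oplus Y$ is tilting, so $\Hom^1(Y,L)=0$. Therefore the surjection in \eqref{eq:exchange} is a right $\add Y$-approximation.

(3) This follows from (2) and the transitivity of $\geq$.
\end{proof}

\begin{remark}\label{rem:join}
In the Dynkin case of \cite{MY}, injectivity is obtained by matching the least common multiple of two generators with the corresponding extremal bound in the silting poset. These do not match here. Let $\EE=(\OO,\OO(1),\OO(2))$ on $\PP^2$. Then
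\[
\sigma_2\EE=(\OO,\Omega(2),\OO(1)),\qquad \sigma_2\sigma_1\EE=(L_\OO\OO(1),L_\OO\OO(2),\OO).
\]
The dual of $L_\OO\OO(k)$ is the cokernel of an injection $\OO(-k)\to\OO^r$, and it follows that $T_{\sigma_2\sigma_1\EE}\geq T_{\sigma_2\EE}$. Thus $T_{\sigma_2\sigma_1\EE}$ is a common upper bound of $T_{\sigma_1\EE}$ and $T_{\sigma_2\EE}$, and it is strictly smaller than $T_{\sigma_1\sigma_2\sigma_1\EE}$.
\end{remark}

\subsection{Silting mutations and the Dehornoy order}

For $\EE\in\Coll(\A)$, let $\mathcal{E}(\EE)$ be the set of blocks which occur in some collection of the orbit $B_N\EE$. In this subsection we prove the following result.

\begin{theorem}\label{main1}
Let $\EE\in\Coll(\A)$.
\begin{itemize}
\item[(1)] The map
\[
\beta\mapsto\bigl(\Fac(\beta\EE)_N,\ldots,\Fac(\beta\EE)_1\bigr)
\]
is strictly increasing from the Dehornoy order to the lexicographic order given by inclusion. In particular, $B_N$ acts freely on $\Coll(\A)$.
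\item[(2)] The map $\beta\mapsto(\beta\EE)_N$ induces a bijection $B_{N-1}\backslash B_N\to\mathcal{E}(\EE)$.
\item[(3)] Any two different elements of $\mathcal{E}(\EE)$ can be labelled $E$ and $F$ in such a way that $F\in\Fac E$ and $\Hom(F,E)=0$.
\end{itemize}
\end{theorem}

For $E,F\in\mathcal{E}(\EE)$ we write $E\prec F$ if there is a chain
\[
E=F_0,\ F_1,\ \ldots,\ F_r=F\qquad(r\geq1)
\]
in which each $(F_{k-1},F_k)$ is a pair of adjacent terms, in this order, of some collection in $B_N\EE$. The relation $\prec$ is transitive by definition.

\begin{lemma}\label{lem:Fac}
If $E\prec F$, then $F\in\Fac E$ and $\Hom(F,E)=0$. In particular, $\Fac F\subsetneq\Fac E$.
\end{lemma}

\begin{proof}
Choose a chain as above. The exchange sequence \eqref{eq:exchange} shows that $F_k\in\Fac F_{k-1}$ for every $k$. Hence $F$ belongs to both $\Fac E$ and $\Fac F_1$. Since $E$ precedes $F_1$ in a collection, we have $\Hom(F_1,E)=0$. As $F\in\Fac F_1$, this gives $\Hom(F,E)=0$. Finally $E\neq0$, so $E\notin\Fac F$.
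\end{proof}

\begin{lemma}\label{lem:positive}
Let $\EE'\in B_N\EE$ and let $\gamma$ be $\sigma_m$-positive. Then $(\gamma\EE')_j=\EE'_j$ for $j>m+1$, and $(\gamma\EE')_{m+1}\prec\EE'_{m+1}$.
\end{lemma}

\begin{proof}
Apply the letters of a $\sigma_m$-positive word for $\gamma$ one at a time. None of them changes a term in a position $j>m+1$. A letter $\sigma_i^{\pm1}$ with $i<m$ does not change the term in position $m+1$ either. The letter $\sigma_m$ replaces that term by its current left neighbour, which is smaller for $\prec$. This happens at least once.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem~\ref{main1}]
(1) Let $\alpha<\beta$, so that $\gamma=\beta\alpha^{-1}$ is $\sigma_m$-positive for some $m$. Apply Lemma~\ref{lem:positive} to $\EE'=\alpha\EE$. The collections $\alpha\EE$ and $\beta\EE$ agree in the positions after $m+1$, and Lemma~\ref{lem:Fac} gives
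\[
\Fac(\alpha\EE)_{m+1}\subsetneq\Fac(\beta\EE)_{m+1}.
\]
So the map is strictly increasing. By Theorem~\ref{thm:Dehornoy} any two different braids are comparable, and therefore $\beta\mapsto\beta\EE$ is injective.

(2) and (3) The braid $\sigma_{N-1}\cdots\sigma_i$ moves the $i$-th term of a collection, unchanged, to position $N$. Hence the map in (2) is surjective. Let $\alpha,\beta\in B_N$. If $\beta\alpha^{-1}\in B_{N-1}$, then $(\beta\EE)_N=(\alpha\EE)_N$. Otherwise, by Theorem~\ref{thm:Dehornoy}, we may assume that $\beta\alpha^{-1}$ is $\sigma_{N-1}$-positive, after exchanging $\alpha$ and $\beta$ if necessary. Then $(\beta\EE)_N\prec(\alpha\EE)_N$ by Lemma~\ref{lem:positive}. Thus $\prec$ is a total order on $\mathcal{E}(\EE)$, and both statements follow from Lemma~\ref{lem:Fac}.
\end{proof}

Two non-zero objects of $\A$ which differ by a shift are equal. So the action stays free when shifts are allowed.

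\begin{corollary}
Let $\EE\in\Coll(\A)$. If the terms of $\beta\EE$ are shifts of the corresponding terms of $\EE$, then $\beta=1$. In particular, the Beilinson collection on $\PP^n$ has trivial stabiliser in $\ZZ^{n+1}\rtimes B_{n+1}$.
\end{corollary}

\subsection{Slopes and Gram matrices}

From now on $X=\PP^n$, $N=n+1$ and $\EE^0=(\OO,\ldots,\OO(n))$. Note that $\delta^k\EE^0=\EE^0\otimes\OO(-k)$. By \eqref{eq:generators} and \eqref{eq:exchange}, every element of $\mathcal{E}(\EE^0)$ is a vector bundle. We write $\mu(E)$ for the slope of $E$, and $G(\EE)=(\chi(E_i,E_j))_{i,j}$ for the Gram matrix of a collection $\EE$. The next result says that freeness can already be seen in the Grothendieck group.

\begin{theorem}\label{main2}
\begin{itemize}
\item[(1)] Let $E,F\in\mathcal{E}(\EE^0)$. Then $E\prec F$ if and only if $\mu(E)<\mu(F)$. In particular, $E\cong F$ if $\mu(E)=\mu(F)$.
\item[(2)] A braid $\beta$ is determined by the sequence of slopes of $\beta\EE^0$.
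\item[(3)] The matrices $G(\alpha\EE^0)$ and $G(\beta\EE^0)$ agree, up to changing the signs of basis vectors, if and only if $\alpha^{-1}\beta\in\langle\delta\rangle$.
\end{itemize}
\end{theorem}

We do not know that the bundles in $\mathcal{E}(\EE^0)$ are stable, so a non-zero morphism between them gives no immediate inequality of slopes. We use total positivity instead. The lemma below is a variant of the fact that Fraser's braid group action \cite{F} preserves the positive Grassmannian.

Identify $K_0(\PP^n)\otimes\QQ$ with $\QQ[h]/(h^N)$ by the Chern character, and let $\ch_a(v)$ be the coefficient of $h^a$ in $v$. For $1\leq k\leq N$ put
\[
[v_1,\ldots,v_k]=\det\bigl(\ch_{a-1}(v_b)\bigr)_{1\leq a,b\leq k}.
\]
These brackets are invariant under $\theta$, which is unitriangular in the basis $(h^a)$. If $J$ is a list of $k-1$ classes with $k<N$, and $a,b,c$ are classes, then
\begin{equation}\label{eq:Plucker}
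[J,b]\,[J,a,c]=[J,a]\,[J,b,c]+[J,c]\,[J,a,b].
\end{equation}
This is the three-term Pl\"ucker relation in $\QQ^{k+1}$ for $a$, $b$, $c$ and the last coordinate vector.

\begin{lemma}\label{lem:minors}
Let $(E_j)_{j\in\ZZ}$ be the helix of a collection in $B_N\EE^0$. Then $[E_{j+1},\ldots,E_{j+k}]>0$ for all $j\in\ZZ$ and $1\leq k\leq N$.
\end{lemma}

\begin{proof}
For $\EE^0$ these brackets are positive multiples of Vandermonde determinants. The braids $\delta^{\pm1}$ only renumber the helix. By \eqref{eq:generators}, it is enough to assume the claim for $(E_j)$ and to prove it for the helix $(E'_j)$ obtained by applying $\sigma_i$ with $i=N-1$. Put $L=L_{E_i}E_{i+1}$, so that $E'_i=L$ and $E'_{i+1}=E_i$. In $K_0$ we have $L=\chi(E_i,E_{i+1})E_i-E_{i+1}$, and hence
\begin{equation}\label{eq:wedge}
L\wedge E_i=E_i\wedge E_{i+1}.
\end{equation}

Let $k=N$. In any helix, the class of $E_j$ is congruent to $(-1)^{N-1}E_{j+N}$ modulo the span of the terms between them, by Section~\ref{ss:blocks}(b). So the bracket of $N$ consecutive terms does not depend on $j$. It is positive for $(E'_j)$ because $[E'_1,\ldots,E'_N]=[E_1,\ldots,E_N]$ by \eqref{eq:wedge}.

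Let $k<N$. An interval of $k$ integers meets at most one of the pairs $\{i,i+1\}+N\ZZ$, and we may assume that this pair is $\{i,i+1\}$. If the interval contains neither element or both, then the bracket is unchanged, by \eqref{eq:wedge}. It remains to consider
\[
m_k=[E_{i-k+1},\ldots,E_{i-1},L]\qquad\text{and}\qquad \ell_k=[E_i,E_{i+2},\ldots,E_{i+k}].
\]

The object $L$ is obtained from $\theta E_{i+1}=E_{i+1-N}$ by right mutations through $E_{i+2-N},\ldots,E_{i-1}$. Hence $m_N=0$. Apply \eqref{eq:Plucker} with $J=(E_{i-k+1},\ldots,E_{i-1})$ and $(a,b,c)=(E_{i-k},L,E_i)$. After reordering and using \eqref{eq:wedge}, we obtain
\[
m_k\,[E_{i-k},J,E_i]=[E_{i-k},J]\,[J,E_i,E_{i+1}]+[J,E_i]\,m_{k+1}.
\]
The four brackets in this identity consist of consecutive terms of $(E_j)$, so they are positive. Descending induction gives $m_k>0$ for $k<N$.

Finally, $\ell_1=[E_i]>0$. Apply \eqref{eq:Plucker} with $J=(E_{i+2},\ldots,E_{i+k})$ and $(a,b,c)=(E_i,E_{i+1},E_{i+k+1})$. We obtain
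\[
[E_{i+1},J]\,\ell_{k+1}=\ell_k\,[E_{i+1},J,E_{i+k+1}]+[J,E_{i+k+1}]\,[E_i,E_{i+1},J].
\]
Again the four brackets are positive, and induction gives $\ell_k>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
(1) By Lemma~\ref{lem:minors} with $k=1,2$, the slopes increase strictly along every collection in $B_N\EE^0$. So $E\prec F$ implies $\mu(E)<\mu(F)$. The converse holds because $\prec$ is a total order.

(2) This follows from (1) and Theorem~\ref{main1}(1).

(3) The action of $B_N$ descends to Gram matrices and is compatible with sign changes, so we may assume that $\alpha=1$. The braid $\delta$ fixes $G(\EE^0)$, since it acts on $\EE^0$ as $-\otimes\OO(-1)$.

Conversely, suppose that $\beta\EE^0=(E_1,\ldots,E_N)$ has the same Gram matrix as $\EE^0$ up to sign changes. By Proposition~\ref{prop:mutation}, the entries $\chi(E_i,E_{i+1})$ are positive for both collections. So the two matrices are equal. Hence the automorphism $\varphi$ of $K_0(\PP^n)$ sending $\OO(i-1)$ to $E_i$ preserves $\chi$.

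As $\chi$ is non-degenerate, $\varphi$ commutes with the action of the Serre functor. It therefore commutes with multiplication by $e^{-Nh}$ and, taking the logarithm, with multiplication by $h$. So $\varphi$ is multiplication by $\ch(E_1)$. Its determinant is the $N$-th power of the rank of $E_1$, which must then be $1$. It follows that $\mu(E_i)=c+i-1$, where $c=c_1(E_1)\in\ZZ$. These are the slopes of $\delta^{-c}\EE^0$, and (2) gives $\beta=\delta^{-c}$.
\end{proof}

\begin{remark}
By \cite{G}, the Stokes matrices of the quantum cohomology of $\PP^n$ form, up to signs, the braid group orbit of $G(\EE^0)$. Theorem~\ref{main2}(3) identifies this orbit with $B_{n+1}/\langle\delta\rangle$.
\end{remark}

\subsection{Spherical twist functors}

Let $Z$ be the total space of $\omega_{\PP^n}$ and let $s\colon\PP^n\to Z$ be the zero section. If $E$ is an exceptional bundle, then $s_*E$ is spherical \cite{ST,Br}. The twist functor $\tw_{s_*E}$ sends $Y$ to the cone of the evaluation $\Hom^\bullet(s_*E,Y)\otimes s_*E\to Y$, and it is an autoequivalence of $\Db(\coh Z)$.

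\begin{theorem}\label{main3}
Let $n\geq2$ and $\EE\in B_N\EE^0$. Then $\tw_{s_*E_1},\ldots,\tw_{s_*E_N}$ freely generate a free group of autoequivalences of $\Db(\coh Z)$. This group contains no non-zero power of the shift.
\end{theorem}

The proof is a ping-pong argument for an equivariant Euler form. Such forms were used to study mutations on $\PP^n$ by Cotti--Varchenko \cite{CV}.

\begin{proof}
For bundles $E$ and $F$ on $\PP^n$, the Koszul resolution of the zero section and Serre duality give
\begin{equation}\label{eq:local}
\Hom^\bullet_Z(s_*E,s_*F)\cong\Hom^\bullet(E,F)\oplus D\Hom^\bullet(F,E)[-N].
\end{equation}
For an exceptional pair $(E,F)$, it follows that $s_*L_EF\cong\tw_{s_*E}(s_*F)[-1]$. So the twist along $s_*L_EF$ is $\tw_{s_*E}\tw_{s_*F}\tw_{s_*E}^{-1}$. Thus a mutation changes the tuple of twists by a Nielsen transformation, and it suffices to treat one collection in the orbit.

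We take $F_j=\Omega^{n-j}(n-j)$ for $0\leq j\leq n$, which lies in the orbit because $\Omega^k(k)=L_\OO\cdots L_{\OO(k-1)}\OO(k)$. Write $\PP^n$ as the space of lines in $V$. By \cite{Be}, $\Hom^\bullet(F_l,F_j)=\Lambda^{j-l}V$ for $l\leq j$. Put $S_j=s_*F_j$ and $\tw_j=\tw_{S_j}$.

Let $H=\mathbb{G}_m\times\mathbb{G}_m$ act on $Z$ as follows. The first factor acts on $V$ with weights $N-1,N-3,\ldots,1-N$, and the second factor scales the fibres. Denote their basic characters by $t$ and $q$. The objects $S_j$ are equivariant. The functors $\tw_j^{\pm1}$ are defined by evaluation and coevaluation maps, so they lift to mutually inverse functors on the equivariant derived category. Let $\chi_H$ be the equivariant Euler form, with values in $\ZZ[t^{\pm1},q^{\pm1}]$, and let $\deg$ be the highest degree in $t$.

Let $v\colon\ZZ\to\ZZ$ be the $N$-periodic function with $v(k)=k(N-k)$ for $0\leq k\leq N$. The character of $\Lambda^kV$ has degree $v(k)$, and $D\Lambda^kV\cong\Lambda^{N-k}V$. Hence \eqref{eq:local}, after replacing $q$ by $q^{-1}$ if necessary, gives
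\[
\deg\chi_H(S_l,S_j)=v(j-l),\qquad \chi_H(S_j,S_j)=1-z,\quad\text{where }z=(-1)^nq.
\]
For $0<a,b<N$, the number $v(a)+v(b)-v(a+b)$ equals $2ab$ if $a+b\leq N$, and $2(N-a)(N-b)$ otherwise. Therefore
\begin{equation}\label{eq:subadditive}
v(a)+v(b)>v(a+b)\qquad\text{whenever }a,b\notin N\ZZ.
\end{equation}

For an equivariant object $Y$, put $y_l=\chi_H(S_l,Y)$. We say that $Y$ has \emph{type $j$} if all the $y_l$ are non-zero and there is an integer $c$ with $\deg y_l=c+v(j-l)$ for all $l$. The type is unique, because $j$ is the only index at which $\deg y_l$ is minimal. The object $S_j$ has type $j$.

We claim that if $Y$ has type $j$, $b\neq j$ and $m\neq0$, then $Y'=\tw_b^mY$ has type $b$. The defining triangle of $\tw_b$ gives, for all $m\in\ZZ$,
\[
y'_l=y_l-\frac{1-z^m}{1-z}\,y_b\,\chi_H(S_l,S_b).
\]
The fraction is non-zero and does not involve $t$. For $l=b$ we get $y'_b=z^my_b$, which has degree $c'=c+v(j-b)$. For $l\neq b$ the second term has degree $c'+v(b-l)$. By \eqref{eq:subadditive} this is larger than $\deg y_l$, so $\deg y'_l=c'+v(b-l)$. The claim follows.

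Let $g=\tw_{b_r}^{m_r}\cdots\tw_{b_1}^{m_1}$ be a non-empty reduced word. Since $N\geq3$, we can choose $j\notin\{b_1,b_r\}$. By the claim, $gS_j$ has type $b_r$. Suppose that $gS_j\cong S_j[p]$ in $\Db(\coh Z)$. Then $\Hom(S_j[p],gS_j)$ is a one-dimensional representation of $H$, so the isomorphism is equivariant after twisting by a character. Thus $gS_j$ has type $j$, a contradiction.
\end{proof}

\end{document}
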